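\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}[1]{\overline{#1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Sharpness of the depinning transition]{Sharpness of the depinning transition for the lattice quenched Edwards--Wilkinson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The quenched Edwards--Wilkinson model describes an elastic interface pulled through a random medium by a constant force. Earlier rigorous work shows that the interface stops under a weak force and advances at positive speed under a strong one, which leaves room for an intermediate regime. For the lattice model with independent, vertically stationary columns, we prove that in every dimension a single critical force separates the two behaviors, with power-law bounds on both sides. We also construct the velocity as a function of the force and obtain algebraic convergence rates. The proof combines the maximum principle with a new concentration inequality for a cell problem.
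\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Domain walls in impure magnets and charge-density waves are examples of elastic objects driven through a frozen random medium \cite{Fisher,Wiese}. The standard model for such motion is the \emph{quenched Edwards--Wilkinson equation}. In its lattice form the interface is the graph of a function $u(\cdot,t):\Z^d\to\R$ that solves
\begin{equation}\label{eq:QEW}
\left\{\begin{aligned}
\partial_t u&=\Delta u+F-f_x(u)&&\text{in }\Z^d\times(0,\infty)\\
u&=0&&\text{on }\Z^d\times\{0\}.
\end{aligned}\right.
\end{equation}
Here $\Delta w(x)=\sum_{|y-x|=1}(w(y)-w(x))$, the constant $F$ is the driving force, and $f_x(y)$ is the random force with which the medium resists at height $y$ above the site $x$. We call $f_x$ the \emph{column} at $x$. The physical theory of \eqref{eq:QEW} starts from the premise that there is one critical force $F_c$. Below $F_c$ the interface is \emph{pinned}. Above $F_c$ it is \emph{ballistic}, with a velocity that behaves like a power of $F-F_c$ \cite{NF,NSTL}.

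For periodic media, Dirr and Yip \cite{DY} proved that such a threshold exists. For random media the rigorous results, some of which concern the version of \eqref{eq:QEW} on $\R^d$, deal with extreme forces. Dirr, Dondl and Scheutzow \cite{DDS} proved pinning for small $F$. For large $F$ and unbounded obstacles, Coville, Dirr and Luckhaus \cite{CDL} ruled out stationary solutions when $d=1$. Dondl and Scheutzow then proved ballistic motion for large $F$, first for $d=1$ \cite{DS12} and later on $\Z^d$ under an exponential moment condition \cite{DS17}. Bodineau and Teixeira \cite{BT} used renormalization to derive positive speed from a finite-size criterion in discrete interface models. These works leave open whether there is an interval of forces for which the interface escapes to infinity at zero speed. The concern is a real one, since \cite{DS17} exhibits sub-ballistic motion in a medium with dependent obstacles. As far as we know, the question has not been answered for \eqref{eq:QEW} in any dimension.

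We show that there is no such interval when the columns are independent and their law is invariant under vertical shifts. The main obstacles are that \eqref{eq:QEW} has no evident subadditive structure, that the slope of the interface is not bounded, and that a change in one column can set off a large avalanche. Moreover, an upper bound on the velocity, however small, does not by itself produce a barrier that stops the interface.

Our strategy is the one used by Cook and Calder \cite{CC} to quantify the continuum limit of nondominated sorting, which builds on \cite{ACS,BB}. They use an exact symmetry to reduce a family of cell problems to a single one, control its fluctuations by Azuma's inequality, and take a union bound over polynomially many cells. The discrete solution then cannot touch a suitable test function in the interior of the domain. In \cite{CC} the symmetry is dilation of the coordinate axes. Here it is the \emph{statistical tilt symmetry} of the physics literature \cite{NF,SVBO}, which trades the curvature of a test function for a change of force. The same symmetry underlies the study of ground states in \cite{DEHP}. We also borrow the use of an obstacle in the cell problem from \cite{CSW}, and the gluing of local barriers from \cite{DDS}.

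The new ingredient is the fluctuation estimate. We compensate for a change in a whole hyperplane of columns by putting a kink in the interface, and we run the martingale argument on the starting level needed to reach a given height. The result is that the height in a box of side $L$ fluctuates by at most about $L^{3/2}$, uniformly in time. Since $3/2<2$, these fluctuations can be absorbed by a small change in the force.

\section{Main results}\label{sec:results}
We make the following assumptions throughout.
\begin{enumerate}
\item[(A1)] The columns $(f_x)_{x\in\Z^d}$ are independent and identically distributed, and each is a locally Lipschitz function from $\R$ to $\R$.
\item[(A2)] For every $a\in\R$, the functions $f_0(\cdot+a)$ and $f_0$ have the same law.
\item[(A3)] The random variable $\sup_{[0,1]}|f_0|$ has finite moments of all orders.
\end{enumerate}
No sign condition and no mixing in the vertical direction are required. Examples include Lipschitz bumps with independent exponential strengths placed at the points of a Poisson process on each column, smooth stationary Gaussian processes, and the random phase model $f_x(y)=\sin(y-\theta_x)$ with $\theta_x$ uniform. Some control of the tails is needed, because heavy-tailed obstacles can pin an interface at every force \cite{DJS}.

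For an integer $L\geq1$ we set
\[
Q_L=\{x\in\Z^d:|x|_\infty<L\},\qquad \partial Q_L=\{x\in\Z^d:|x|_\infty=L\},
\]
and $\ov Q_L=Q_L\cup\partial Q_L$. The letters $C,c$ denote positive constants that may vary from one occurrence to the next. They depend on $d$, on the law of $f_0$, and on the parameters $\gamma,\delta,k,N,F_*$ when these are present. Solutions are defined in Section \ref{sec:def}. When we say that a statement about $u$ holds with probability at least $q$, we mean that it holds for every solution on an event of probability at least $q$.

Our main result is the sharpness of the transition.

\begin{theorem}\label{thm:sharp}
There is a deterministic $F_c\in\R$ such that the following hold for all $\gamma>0$, $k\geq1$ and $\eps\in(0,1]$.
\begin{enumerate}
\item[(a)] Let $F\leq F_c-\eps$ and $a\geq C\eps^{-3-\gamma}$. With probability at least $1-Ca^{-k}$ there is a function $W:\Z^d\to[0,\infty)$ with $W(0)\leq a$ such that
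\[
\Delta W+F-f_x(W)\leq0\ \text{ in }\Z^d\qquad\text{and}\qquad u(\cdot,t)\leq W\ \text{ for all }t\geq0.
\]
In particular, $\sup_{t\geq0}u(x,t)<\infty$ for every $x$, almost surely.
\item[(b)] Let $F\geq F_c+\eps$. Then almost surely, for every $x$,
\[
\liminf_{t\to\infty}\frac{u(x,t)}{t}\geq c\,\eps^{2d+1+\gamma}.
\]
\end{enumerate}
\end{theorem}

Applied to $-u$, the theorem gives a second threshold $F_c^-\leq F_c$ for downward motion. For $F_c^-<F<F_c$ the interface stays bounded at every site.

\begin{remark}\rm
The exponent $3$ in (a) cannot be lowered when $d=1$. Let each column be constant, equal to a standard Gaussian variable, and let $p_s$ be the heat kernel of $\Delta$. Then $u(0,t)$ is Gaussian with mean $Ft$ and variance $\int_0^t\int_0^tp_{s+s'}(0)\,ds\,ds'\asymp t^{3/2}$. So $F_c=0$, and for $F=-\eps$ the probability that $u(0,\eps^{-4})\geq\eps^{-3}$ is bounded below. We do not expect the exponent in (b) to be optimal.
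\end{remark}

The proof of Theorem \ref{thm:sharp} relies on a quantitative law of large numbers.

\begin{theorem}\label{thm:velocity}
There is a deterministic nondecreasing function $v:\R\to\R$, with $v(F)\to\pm\infty$ as $F\to\pm\infty$, that has the following property. Let $F_*>0$, $k\geq1$, $|F|\leq F_*$ and $T\geq1$. With probability at least $1-CT^{-k}$,
\[
v\big(F-t^{-1/10}\big)-t^{-1/10}\leq\frac{u(0,t)}{t}\leq v\big(F+t^{-1/10}\big)+t^{-1/10}\qquad\text{for all }t\geq T.
\]
\end{theorem}

Thus $u(x,t)/t\to v(F)$ almost surely at every continuity point of $v$, and so for all but countably many $F$. The critical force in Theorem \ref{thm:sharp} is
\begin{equation}\label{eq:Fc}
F_c=\inf\{F:v(F)>0\}.
\end{equation}
It can also be read off from a finite box. Given $\gamma>0$, let
\[
F_L=\max_{w:\ov Q_L\to[0,L^{3/2+\gamma}]}\ \min_{x\in Q_L}\big(f_x(w(x))-\Delta w(x)\big)
\]
be the largest force that can be held in $Q_L$ by a barrier of height at most $L^{3/2+\gamma}$.

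\begin{theorem}\label{thm:finite}
For $\gamma\in(0,1/100]$ and $k\geq1$ we have
\[
\p\big(|F_L-F_c|>L^{-1/2+2\gamma}\big)\leq CL^{-k}.
\]
\end{theorem}

We do not determine what happens at $F=F_c$, nor whether $v$ is continuous. The proofs use (A1) and (A2) in an essential way. They do not cover the equation on $\R^d$, or media that are invariant only under integer vertical shifts.

\subsection{Definition of Solution}\label{sec:def}
An \emph{environment} is a family $g=(g_x)$ of locally Lipschitz functions.

\begin{definition}\rm
Let $D\subset\Z^d$ and let $I$ be an interval. Let $w$ be defined for $t\in I$ on $D$ and on the sites adjacent to $D$, and be $C^1$ in $t$. We call $w$ a \emph{supersolution for $(F,g)$} in $D\times I$ if
\[
\partial_tw\geq\Delta w+F-g_x(w)\quad\text{in }D\times I,
\]
and a \emph{subsolution} if the reverse inequality holds. A \emph{solution of \eqref{eq:QEW}} is a function $u$ that is both a sub- and a supersolution for $(F,f)$ in $\Z^d\times[0,\infty)$, vanishes at $t=0$, and satisfies $\sup_{t\leq T}|u(x,t)|=O(1+|x|)$ for every $T$.
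\end{definition}

Lemma \ref{lem:growth} shows that solutions exist almost surely. We never need uniqueness.

\subsection{Outline of Proof of Theorem \ref{thm:sharp}}
In the cell problem we run the interface in $Q_L$, with its boundary held at height zero and a floor that keeps it from moving down. Its height is within $h\approx L^{3/2}$ of its mean, with a failure probability small enough to survive a union bound over any polynomial number of cells. We ask whether the mean height reaches $3h$ somewhere by time $L^{d+2}$.

Suppose that it does. Then every cell lifts a prescribed site well above its floor. The infinite interface therefore cannot touch a floor that rises by $h$ in each period of length $L^{d+2}$, and its speed is at least about $L^{-d-1/2}$.

Suppose that it does not. The cell solution is monotone in time, so at some instant all its sites move at speed $O(h/L^2)$. At that instant it is a time-independent barrier for a slightly smaller force. By the tilt symmetry we may bend this barrier into a trap whose rim is higher than its center. This costs a further $O(h/L^2)$ in force, and such traps stop the infinite interface.

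Both conclusions are valid only in a space-time window of polynomial size. But the windows for $L$ and $2L$ overlap, so the two scales must give the same answer up to a change of force of order $h/L^2\approx L^{-1/2}$. These changes are summable over dyadic scales, and a single threshold emerges.

\subsection{Outline of Paper}
Section \ref{sec:prelim} contains the maximum principle, the tilt symmetry and a crude growth bound. Section \ref{sec:cell} treats the cell problem, and Section \ref{sec:touch} transfers information from the cells to the infinite interface. Theorems \ref{thm:velocity} and \ref{thm:sharp} are proved in Section \ref{sec:proofs}, and Theorem \ref{thm:finite} in Section \ref{sec:finite}.

\section{Maximum Principle and growth estimates}\label{sec:prelim}
The following comparison principle is known in physics as the no-passing rule \cite{Middleton}.

\begin{lemma}\label{lem:comparison}
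Let $D$ be finite, and let $w_1$ and $w_2$ be a sub- and a supersolution for $(F,g)$ in $D\times[t_0,t_1]$. Suppose that $w_1\leq w_2$ on $D$ at time $t_0$, and at all times on the sites outside $D$ that are adjacent to $D$. Then $w_1\leq w_2$ in $D\times[t_0,t_1]$.
\end{lemma}
\begin{proof}
Let $K$ be a Lipschitz constant for the functions $g_x$, $x\in D$, on an interval containing the values of $w_1$ and $w_2$. Given $\eta>0$, suppose that $w_1-w_2$ reaches $\eta e^{(K+1)t}$ for the first time at $(x,t)$. Then $t>t_0$ and $\Delta(w_1-w_2)(x,t)\leq0$. Hence
\[
(K+1)\eta e^{(K+1)t}\leq\partial_t(w_1-w_2)(x,t)\leq K\eta e^{(K+1)t},
\]
which is impossible. Now let $\eta\to0$.
\end{proof}

Given $\phi:\Z^d\to\R$, the \emph{tilt} of an environment $g$ by $\phi$ is
\[
g^\phi_x(y)=g_x(y+\phi(x)).
\]
We will tilt mostly by paraboloids, for which we note that $\Delta|x|^2=2d$.

\begin{lemma}\label{lem:tilt}
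The tilt has the following properties.
\begin{enumerate}
\item[(a)] If $\phi$ is deterministic, then $f^\phi$ has the same law as $f$.
\item[(b)] A function $w$ is a supersolution for $(F,g)$ if and only if $w-\phi$ is a supersolution for $(F+\Delta\phi,g^\phi)$. The same holds for subsolutions.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from (A1) and (A2), and part (b) by substitution.
\end{proof}

We now fix notation for the rest of the paper. Let $\delta\in(0,1/100]$ and let $N\geq3$ be an integer. To each scale $L$ we attach
\[
M=L^\delta,\qquad h=L^{3/2+2\delta},\qquad \rho=h/L^2=L^{-1/2+2\delta},\qquad R=L^N.
\]
We write $h_L,\rho_L$ when several scales appear together. We always take $L$ larger than a constant. An event holds \emph{with overwhelming probability} if, for every $k$, it fails with probability at most $CL^{-k}$. The truncated environment is
\[
\bar f_x=\max\{-M,\min\{f_x,M\}\}.
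\]
Truncation commutes with tilting, so Lemma \ref{lem:tilt}(a) holds for $\bar f$ as well. By (A2), (A3) and a union bound, with overwhelming probability
\begin{equation}\label{eq:notrunc}
f_x=\bar f_x\ \text{ on }[0,L^2]\quad\text{for all }x\in Q_L.
\end{equation}

\begin{lemma}\label{lem:growth}
Almost surely, \eqref{eq:QEW} has a solution for every $F$. With overwhelming probability, every solution with $|F|\leq3M$ satisfies
\begin{equation}\label{eq:growth}
|u(x,t)|\leq5Mt+1\quad\text{and}\quad f_x(u(x,t))=\bar f_x(u(x,t))\qquad\text{on }\ov Q_R\times[0,R].
\end{equation}
\end{lemma}
\begin{proof}
Let $\kappa=\delta/(8N)$ and $K=\sup_{x,y}|f_x(y)|(1+|x|+|y|)^{-\kappa}$. A union bound over $x$ and over unit intervals in $y$, together with (A2) and (A3), gives $\p(K>\lambda)\leq C\lambda^{-k}$ for every $k$. So $K\leq L^{\delta/8}$ with overwhelming probability, and we assume this. Let
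\[
w(x,t)=5Mt+\tfrac12+(1+t)\sigma(x),\qquad\sigma(x)=R^{-4}|x|^2.
\]
For $t\leq R$ and all $x$ we have $1+|x|+w\leq CR^2(1+\sigma)$. Hence, for $|y|\leq w(x,t)$,
\begin{equation}\label{eq:fbound}
|f_x(y)|\leq CL^{3\delta/8}(1+\sigma)^\kappa\leq M^{1/2}(1+\sigma)^{1/2}\leq\tfrac12(M+1+\sigma).
\end{equation}
On the other hand, $\partial_tw-\Delta w\geq5M+\sigma-1$. It follows that $w$ is a supersolution and $-w$ a subsolution for $(F,f)$ in $\Z^d\times[0,R]$. A solution grows at most linearly in $x$, so Lemma \ref{lem:comparison} on a large enough box gives $|u|\leq w$. On $\ov Q_R\times[0,R]$ we have $(1+t)\sigma\leq\frac12$. This and \eqref{eq:fbound} give \eqref{eq:growth}.

For existence, fix $F$ and an environment with $K<\infty$. For every large $L$, the barriers $\pm w$ also bound the solutions of the equation in finite boxes with zero initial and boundary values. By the Arzel\`a--Ascoli theorem, a subsequence of these converges as the box grows. The limit solves the equation and satisfies \eqref{eq:growth} for all large $L$, so it has the required growth.
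\end{proof}

\section{Fluctuation estimates for the cell problem}\label{sec:cell}
Let $|F|\leq3M$, let $s\in\R$, and let $g$ be an environment bounded by $M$. The \emph{cell solution} $U=U[F,s,g]$ at \emph{level} $s$ is the solution of
\begin{equation}\label{eq:cell}
\left\{\begin{aligned}
\partial_tU&=\Delta U+F-g_x(U)+4M(s+1-U)_+&&\text{in }Q_L\times(0,\infty)\\
U&=s&&\text{on }\partial Q_L\times[0,\infty)\text{ and at }t=0.
\end{aligned}\right.
\end{equation}
The last term in the equation plays the role of the floor. We define the cell solution on a translate $z+Q_L$ in the same way. Lemma \ref{lem:comparison} applies to \eqref{eq:cell}, since the floor can be absorbed into the environment.

\begin{lemma}\label{lem:cell}
The cell solution has the following properties.
\begin{enumerate}
\item[(a)] We have $s\leq U\leq s+8Mt$, and $U$ is continuous and nondecreasing in each of $t$, $F$ and $s$.
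\item[(b)] The function $U$ is a supersolution for $(F,g)$ in $Q_L\times[0,\infty)$.
\item[(c)] If $w$ is a supersolution for $(F,g)$ in $Q_L\times[0,T]$ and $w\geq s+1$ on $\ov Q_L\times[0,T]$, then $w\geq U$ there.
\end{enumerate}
\end{lemma}
\begin{proof}
The constant $s$ is a subsolution of \eqref{eq:cell}, and $s+8Mt$ is a supersolution. This gives the bounds, and with them global existence. Comparing $U$ with its time translates gives monotonicity in $t$. Monotonicity in $F$ and $s$ also follows by comparison, and continuity is the usual dependence of an ODE on parameters. Part (b) holds because the floor term is nonnegative. In (c) the floor term vanishes on $w$, so $w$ is a supersolution of \eqref{eq:cell}.
\end{proof}

The next theorem is the key estimate. It is uniform in time and does not involve the Lipschitz constants of the columns.

\begin{theorem}\label{thm:conc}
Let $|F|\leq3M$ and $U=U[F,0,\bar f]$. For all $x_0\in Q_L$, $t\geq0$ and $r>0$,
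\[
\p\big(|U(x_0,t)-\E U(x_0,t)|\geq r\big)\leq2\exp\Big(-\frac{r^2}{64M^2L^3}\Big).
\]
\end{theorem}
\begin{proof}
For an environment $g$ bounded by $M$, let
\[
S(g)=\min\{s\in\R:U[F,s,g](x_0,t)\geq0\}.
\]
By Lemma \ref{lem:cell}(a) the minimum exists and lies in $[-8Mt,0]$, and $S(g)\leq s$ if and only if $U[F,s,g](x_0,t)\geq0$. We have $U[F,s,g]=s+U[F,0,g^s]$, where $g^s$ is the tilt by the constant $s$. Lemma \ref{lem:tilt}(a) therefore gives
\[
\p(S(\bar f)\leq s)=\p(U(x_0,t)\geq-s)\qquad\text{for all }s.
\]
So $-S(\bar f)$ and $U(x_0,t)$ have the same law, and it suffices to prove the estimate for $S(\bar f)$.

Fix an integer $j$ with $|j|<L$, and define the kink $\phi(x)=2M(x_1-j)_+$. Then $0\leq\phi\leq4ML$ on $\ov Q_L$. Also $\Delta\phi=2M$ on the hyperplane $\{x_1=j\}$, and $\Delta\phi=0$ elsewhere. Let $g$ and $\hat g$ be environments bounded by $M$ that agree off this hyperplane. We claim that
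\begin{equation}\label{eq:kink}
S(\hat g^{-\phi})\leq S(g)+4ML.
\end{equation}
To see this, let $s=S(g)$, $s'=s+4ML$ and $w=U[F,s,g]+\phi$. Then
\[
\partial_tw=\Delta w+F-\Delta\phi-g_x(w-\phi)+4M(s+1+\phi-w)_+.
\]
Off the hyperplane, $-\Delta\phi-g_x(w-\phi)=-\hat g^{-\phi}_x(w)$. On the hyperplane $\phi=0$, and
\[
-\Delta\phi-g_x(w)\leq-M\leq-\hat g^{-\phi}_x(w).
\]
Since $s+\phi\leq s'$, the function $w$ is a subsolution of the cell problem at level $s'$ in the environment $\hat g^{-\phi}$, and its initial and boundary values are at most $s'$. Hence
\[
U[F,s',\hat g^{-\phi}](x_0,t)\geq w(x_0,t)\geq U[F,s,g](x_0,t)\geq0,
\]
which proves \eqref{eq:kink}.

Let $G_j$ be the function of the columns in $\{x_1\leq j\}$ obtained from $S$ by integrating out the other columns under the law of $\bar f$. Tilting by $-\phi$ leaves the columns in $\{x_1\leq j\}$ unchanged, and it preserves the joint law of the others. Integrating \eqref{eq:kink} thus gives $G_j(\hat g)\leq G_j(g)+4ML$ whenever $g$ and $\hat g$ agree in $\{x_1<j\}$. The roles of $g$ and $\hat g$ can be exchanged. It follows that the martingale
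\[
\E S(\bar f)=G_{-L}(\bar f),\ G_{-L+1}(\bar f),\ \dots,\ G_{L-1}(\bar f)=S(\bar f)
\]
has $2L-1$ increments, each bounded by $4ML$. Azuma's inequality \cite{Azuma} states that a martingale with $n$ increments bounded by $b$ moves by $r$ or more with probability at most $2\exp(-r^2/(2nb^2))$. This completes the proof.
\end{proof}

We measure the progress of the cell solution by
\[
m_L(F,t)=\max_{x\in Q_L}\E\,U[F,0,\bar f](x,t).
\]
This function is continuous in $t$, nondecreasing in $F$ and $t$, and lies between $0$ and $8Mt$. By symmetry, Theorem \ref{thm:conc} controls every translated and tilted cell.

\begin{corollary}\label{cor:conc}
Let $z$, $s$ and $\phi$ be deterministic, and let $U$ be the cell solution on $z+Q_L$ with force $F$, level $s$ and environment $\bar f^\phi$. For $x\in Q_L$ and $t\geq0$,
\[
\p\big(|U(z+x,t)-s-\E\,U[F,0,\bar f](x,t)|\geq h\big)\leq2\exp(-L^{2\delta}/64).
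\]
\end{corollary}
\begin{proof}
By (A1) and Lemma \ref{lem:tilt}(a), $U(z+\cdot,\cdot)-s$ has the law of $U[F,0,\bar f]$. Take $r=h$ in Theorem \ref{thm:conc}.
\end{proof}

Finally, we show that a slow cell contains a time-independent barrier. Set $A=2^{d+2}$.

\begin{lemma}\label{lem:static}
Suppose that $|F|\leq2M$ and $m_L(F,L^{d+2})\leq3h$.
\begin{enumerate}
\item[(a)] With overwhelming probability there is a time-independent supersolution $w:\ov Q_L\to[0,4h]$ for $(F-A\rho,f)$ in $Q_L$.
\item[(b)] We have $m_L(F-A\rho,t)\leq5h$ for all $t\geq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $U=U[F,0,\bar f]$. By Corollary \ref{cor:conc}, with overwhelming probability $U(\cdot,L^{d+2})\leq4h$ on $Q_L$. On this event the mean value theorem gives a time $t_0\leq L^{d+2}$ with
\[
\sum_{x\in Q_L}\partial_tU(x,t_0)\leq\frac{4h(2L)^d}{L^{d+2}}=A\rho.
\]
Every term of the sum is nonnegative, so $w=U(\cdot,t_0)$ satisfies $0\leq w\leq4h$ and
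\[
\Delta w+F-A\rho-\bar f_x(w)+4M(1-w)_+\leq0\quad\text{in }Q_L.
\]
Together with \eqref{eq:notrunc}, this proves (a). By comparison, it also shows that $U[F-A\rho,0,\bar f]\leq4h$ at all times, with overwhelming probability. For each $(x,t)$, this event meets the event that $U[F-A\rho,0,\bar f](x,t)$ is within $h$ of its mean. This proves (b).
\end{proof}

\section{Lemma For Bounding the Velocity}\label{sec:touch}
The following lemma is our counterpart of the touching lemma in \cite[Section 5]{CC}. Its probability bounds are uniform in $F,F',H$ and $\tau$.

\begin{lemma}\label{lem:touch}
Let $|F|,|F'|\leq3M$, $H>0$ and $1\leq\tau\leq R$. Let $u$ be a solution of \eqref{eq:QEW} with force $F'$.
\begin{enumerate}
\item[(a)] If $m_L(F,\tau)\geq H+h+1$ and $F'\geq F+2d/L$, then with overwhelming probability
\[
u(0,t)\geq\frac{Ht}{\tau}-15M\tau\qquad\text{for all }t\in[0,R].
\]
\item[(b)] If $m_L(F,\tau)\leq H-h$ and $F'\leq F-4dH/L^2$, then with overwhelming probability
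\[
u(0,t)\leq\frac{Ht}{\tau}+H\qquad\text{for all }t\in[0,R].
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We work on the event \eqref{eq:growth}. Call a site $z\in\ov Q_R$ \emph{inner} if $|z|_\infty\leq R/2$, and \emph{outer} otherwise. A cell that contains an inner site lies in $\ov Q_R$.

(a) Let $\phi(x)=-|x|^2/L$ and $\tilde u=u-\phi$. By Lemma \ref{lem:tilt}(b), $\tilde u$ is a supersolution for $(F,\bar f^\phi)$ in $\ov Q_R\times[0,R]$. Define the levels
\[
s_n=nH-5M\tau-3,\qquad0\leq n\leq R/\tau+1.
\]
Since $H\leq m_L(F,\tau)\leq8M\tau$, we have $s_n\leq16MR$. At outer sites, for all these $n$ and all $t\leq R$,
\begin{equation}\label{eq:outer}
\tilde u\geq\frac{R^2}{4L}-5MR-1>s_n+1.
\end{equation}

Let $x_*\in Q_L$ attain the maximum in the definition of $m_L(F,\tau)$. For each inner $z$ and each $n\leq R/\tau$, let $U_{z,n}$ be the cell solution on $z-x_*+Q_L$ with force $F$, level $s_n$ and environment $\bar f^\phi$. There are at most $CR^{d+1}$ such pairs. By Corollary \ref{cor:conc}, with overwhelming probability all of them satisfy
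\[
U_{z,n}(z,\tau)\geq s_n+H+1=s_{n+1}+1.
\]
Assume that this holds. Let $(n+1)\tau\leq t'\leq R$. We claim that
\begin{equation}\label{eq:step}
\tilde u\geq s_n+1\text{ on }\ov Q_R\times[n\tau,t']\ \Longrightarrow\ \tilde u\geq s_{n+1}+1\text{ on }\ov Q_R\times[(n+1)\tau,t'].
\end{equation}
At outer sites this follows from \eqref{eq:outer}. At an inner site $z$, parts (c) and (a) of Lemma \ref{lem:cell} give $\tilde u(z,t)\geq U_{z,n}(z,t-n\tau)\geq U_{z,n}(z,\tau)$ for $t\in[(n+1)\tau,t']$.

By \eqref{eq:growth}, $\tilde u>s_0+1$ on $\ov Q_R\times[0,\tau]$. If $\tilde u$ touched $s_0+1$ for the first time at some $t'\in(\tau,R]$, then \eqref{eq:step} with $n=0$ would give $\tilde u(\cdot,t')\geq s_1+1$, a contradiction. So $\tilde u\geq s_0+1$ on $\ov Q_R\times[0,R]$. Applying \eqref{eq:step} repeatedly with $t'=R$, we obtain
\[
u(0,t)\geq s_{\lfloor t/\tau\rfloor}+1\geq\frac{Ht}{\tau}-H-5M\tau-2\geq\frac{Ht}{\tau}-15M\tau.
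\]

(b) Now let $\phi(x)=|x|^2/L$ and $\tilde u=u-\phi$. Since $H\geq h\geq L$, we have $\Delta\phi\leq2dH/L^2$. So $\tilde u$ is a subsolution for $(F-2dH/L^2,\bar f^\phi)$ in $\ov Q_R\times[0,R]$. By \eqref{eq:growth}, $\tilde u<0$ at outer sites for $t\leq R$.

For each inner $z$ let $\psi_z(x)=H|x-z|^2/L^2$. For $0\leq n\leq R/\tau$, let $U_{z,n}$ be the cell solution on $z+Q_L$ with force $F$, level $nH$ and environment $\bar f^{\phi+\psi_z}$. By Lemmas \ref{lem:cell}(b) and \ref{lem:tilt}(b), the function
\[
P_{z,n}=U_{z,n}+\psi_z
\]
is a supersolution for $(F-2dH/L^2,\bar f^\phi)$ in $z+Q_L$. It is at least $nH$ everywhere, and at least $(n+1)H$ on $z+\partial Q_L$. By Corollary \ref{cor:conc} and monotonicity in time, with overwhelming probability all pairs $(z,n)$ satisfy
\begin{equation}\label{eq:center}
P_{z,n}(z,t)<(n+1)H\qquad\text{for }0\leq t\leq\tau.
\end{equation}

Assume this, and suppose that $\tilde u\leq nH$ on $\ov Q_R$ at time $n\tau$, as is the case for $n=0$. Suppose further that $\tilde u$ first reaches $(n+1)H$ at a site $z$ and a time $t'\leq\min\{(n+1)\tau,R\}$. Then $z$ is inner, and $\tilde u\leq(n+1)H$ on $\ov Q_R\times[n\tau,t']$. Lemma \ref{lem:comparison} on $(z+Q_L)\times[n\tau,t']$ gives $\tilde u(z,t')\leq P_{z,n}(z,t'-n\tau)$, which contradicts \eqref{eq:center}. By induction on $n$, we conclude that $u(0,t)\leq(\lfloor t/\tau\rfloor+1)H$ for $t\leq R$.
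\end{proof}

\section{Proofs of the Velocity and Sharpness Theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:velocity}}
We define a velocity at each scale, and then use the infinite interface to show that consecutive scales agree.

\begin{proof}[Proof of Theorem \ref{thm:velocity}]
Take $\delta=1/200$ and $N=3$, and let $L$ be a power of $2$. Set
\[
H_L=L^{7/4},\qquad\eps_L=\frac{Mh}{H_L}=L^{-1/4+3\delta}.
\]
For $|F|\leq3M$ define
\[
\tau_L(F)=\inf\{t:m_L(F,t)\geq H_L\},\qquad V_L(F)=\frac{H_L}{\tau_L(F)},
\]
with $V_L(F)=0$ if $\tau_L(F)=\infty$. Then $V_L$ is nondecreasing, $V_L\leq8M$ and $\tau_L\geq1$.

\emph{Step 1.} We claim that for $|F|\leq3M-1$, with overwhelming probability,
\begin{equation}\label{eq:onescale}
V_L(F-\eps_L)-C\eps_L\leq\frac{u(0,t)_+}{t}\leq V_L(F+\eps_L)+C\eps_L\qquad\text{for all }t\in[L^{9/4},L^3].
\end{equation}

For the upper bound, apply Lemma \ref{lem:touch}(b) with cell force $F+\eps_L$, with $H=H_L+h$, and with $\tau=\min\{\tau_L(F+\eps_L),L^3\}$. This is allowed because $4dH/L^2\leq\eps_L$. It remains to note that $H/t\leq\eps_L$ and
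\[
\frac H\tau\leq\Big(1+\frac h{H_L}\Big)V_L(F+\eps_L)+\frac{H}{L^3}\leq V_L(F+\eps_L)+C\eps_L.
\]

The lower bound is trivial unless $V_L(F-\eps_L)\geq\eps_L$. In that case $\tau=\tau_L(F-\eps_L)$ is at most $L^{2-3\delta}$. Apply Lemma \ref{lem:touch}(a) with cell force $F-\eps_L$ and $H=H_L-h-1$. Since $H/\tau\geq V_L(F-\eps_L)-C\eps_L$ and $M\tau/t\leq\eps_L$, the claim follows.

\emph{Step 2.} The time $t=L^3$ is covered by \eqref{eq:onescale} at both scales $L$ and $2L$. With positive probability a solution exists and satisfies both estimates. The functions $V_L$ are deterministic, so for $|F|\leq3M-2$ we obtain
\[
V_L(F-2\eps_L)-C\eps_L\leq V_{2L}(F)\leq V_L(F+2\eps_L)+C\eps_L.
\]
We iterate this, using $\sum_{j\geq0}\eps_{2^jL}\leq C\eps_L$. The function $v_+(F)=\limsup_{j\to\infty}V_{2^j}(F)$ is then finite, nonnegative and nondecreasing, and
\begin{equation}\label{eq:vplus}
V_L(F-C\eps_L)-C\eps_L\leq v_+(F)\leq V_L(F+C\eps_L)+C\eps_L\qquad\text{for }|F|\leq3M-3.
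\end{equation}
Therefore, for $|F|\leq F_*$ and large $L$, \eqref{eq:onescale} implies
\begin{equation}\label{eq:plus}
v_+(F-C\eps_L)-C\eps_L\leq\frac{u(0,t)_+}{t}\leq v_+(F+C\eps_L)+C\eps_L.
\end{equation}

\emph{Step 3.} The function $-u$ solves \eqref{eq:QEW} with force $-F$ and columns $y\mapsto-f_x(-y)$, which also satisfy (A1)--(A3). Let $\check v_+$ be the function that Step 2 produces for these columns, and set
\[
v(F)=v_+(F)-\check v_+(-F).
\]
This function is nondecreasing. Subtracting the estimates \eqref{eq:plus} for $u$ and $-u$ gives, with overwhelming probability,
\[
v(F-C\eps_L)-C\eps_L\leq\frac{u(0,t)}{t}\leq v(F+C\eps_L)+C\eps_L\qquad\text{for all }t\in[L^{9/4},(2L)^{9/4}].
\]
In this range $\eps_L\leq Ct^{-1/9+1/150}$, which is $o(t^{-1/10})$. Summing the failure probabilities over dyadic $L$ with $(2L)^{9/4}\geq T$ proves the stated estimate for large $T$. For bounded $T$ it holds after enlarging $C$.

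\emph{Step 4.} The function $w=\frac12Mt(1-|x|^2/L^2)$ satisfies $\partial_tw-\Delta w\leq M$ for $t\leq L^2/(2d)$, and it is nonpositive on $\partial Q_L$. So it lies below $U[2M,0,\bar f]$ up to that time. Hence $V_L(2M)\geq M/2$, and \eqref{eq:vplus} shows that $v_+(F)\to\infty$ as $F\to\infty$. The same is true of $\check v_+$. Both functions are nonnegative and nondecreasing, so $v(F)\to\pm\infty$ as $F\to\pm\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}
Define $F_c$ by \eqref{eq:Fc}, which is finite by Theorem \ref{thm:velocity}. From now on $\delta\in(0,1/100]$ is arbitrary, and
\[
N=10(d+2),\qquad\tau=L^{d+2}=R^{1/10},\qquad B=A+24d+1.
\]
The first step is a dichotomy. The speed in its first alternative is much larger than the speed in its second.

\begin{proposition}\label{prop:dichotomy}
Let $|F-F_c|\leq1$ and let $L$ be large.
\begin{enumerate}
\item[(a)] If $m_L(F,\tau)\geq3h$, then $v(F+B\rho)\geq L^{-d-1/2}$.
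\item[(b)] If $m_L(F,\tau)\leq3h$, then $v(F-B\rho)\leq2L^{-d-2}$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Let $u$ be a solution with force $F'=F+2d/L$. We use Lemma \ref{lem:touch}(a) with $H=h$, and Theorem \ref{thm:velocity} at time $R$. With positive probability,
\[
\frac h\tau-\frac{15M\tau}{R}\leq\frac{u(0,R)}{R}\leq v(F'+\tau^{-1})+\tau^{-1}.
\]
Hence $v(F+B\rho)\geq(h-2)/\tau\geq L^{-d-1/2}$.

(b) By Lemma \ref{lem:static}(b), $m_L(F-A\rho,R)\leq5h$. Let $u$ be a solution with force $F'=F-A\rho-24d\rho$. We use Lemma \ref{lem:touch}(b) with $H=6h$ and with $R$ in place of $\tau$, and again Theorem \ref{thm:velocity}. With positive probability,
\[
v(F'-\tau^{-1})-\tau^{-1}\leq\frac{u(0,R)}{R}\leq\frac{12h}{R}\leq\tau^{-1}.
\]
Hence $v(F-B\rho)\leq2/\tau$.
\end{proof}

\begin{corollary}\label{cor:window}
There is a constant $B_1$ such that the following hold for all large $L$.
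\begin{enumerate}
\item[(a)] We have $v(F_c+B_1\rho)\geq L^{-d-1/2}$.
\item[(b)] With overwhelming probability there is a time-independent supersolution $w:\ov Q_L\to[0,4h]$ for $(F_c-B_1\rho,f)$ in $Q_L$.
\end{enumerate}
\end{corollary}
\begin{proof}
Choose $B_1\geq2B+A$ so that $2B\sum_{j\geq0}\rho_{2^jL}<B_1\rho_L$ for all $L$.

(a) Let $L_j=2^jL$. Define $F^{(0)}=F_c+B_1\rho_L$ and $F^{(j+1)}=F^{(j)}-2B\rho_{L_j}$. These forces decrease to a limit $F^{(\infty)}>F_c$. Suppose that
\begin{equation}\label{eq:slow}
v(F^{(j)})<L_j^{-d-1/2}.
\end{equation}
Consider the force $F^{(j)}-B\rho_{L_j}$ at scale $L_j$. By \eqref{eq:slow}, the hypothesis of Proposition \ref{prop:dichotomy}(a) fails. So part (b) of that proposition applies, and
\[
v(F^{(j+1)})\leq2L_j^{-d-2}<L_{j+1}^{-d-1/2}.
\]
Thus, if \eqref{eq:slow} held for $j=0$, it would hold for all $j$. This would give $v(F^{(\infty)})\leq0$, contrary to \eqref{eq:Fc}.

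(b) By \eqref{eq:Fc} we have $v(F_c-B\rho)\leq0$. Proposition \ref{prop:dichotomy}(a) then forces $m_L(F_c-2B\rho,\tau)<3h$. Now apply Lemma \ref{lem:static}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Choose $\delta$ so small that
\[
\frac{3/2+2\delta}{1/2-2\delta}\leq3+\gamma\qquad\text{and}\qquad\frac{d+1/2}{1/2-2\delta}\leq2d+1+\gamma.
\]

(a) Let $\eta=\eps/(4d)$, and let $\ell$ be the largest integer with $5h_\ell\leq a$. If the constant in the hypothesis $a\geq C\eps^{-3-\gamma}$ is large enough, then $\ell$ is large and
\begin{equation}\label{eq:ell}
(B_1+10d)\rho_L\leq\eps/2\quad\text{and}\quad10\rho_L\leq\eta\qquad\text{for all }L\geq\ell.
\end{equation}
We glue together one local barrier for each site, using larger cells far from the origin. Let $b(x)=5h_\ell+\eta|x|^2$. For $z\in\Z^d$ set
\[
L_z=\max\{\ell,\lfloor|z|_\infty/2\rfloor\},\qquad\phi_z(x)=b(x)-5h_{L_z}+5\rho_{L_z}|x-z|^2.
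\]
Apply Corollary \ref{cor:window}(b) at scale $L_z$, on the box $z+Q_{L_z}$ and in the environment $f^{\phi_z}$. Outside an event of probability at most $\sum_zCL_z^{-k'}\leq C\ell^{d-k'}$, this gives for every $z$ a supersolution $w_z:z+\ov Q_{L_z}\to[0,4h_{L_z}]$ for $(F_c-B_1\rho_{L_z},f^{\phi_z})$. We take $k'$ large enough that this probability is at most $Ca^{-k}$.

Let $P_z=w_z+\phi_z$. By \eqref{eq:ell},
\[
F+\Delta\phi_z=F+\eps/2+10d\rho_{L_z}\leq F_c-B_1\rho_{L_z}.
\]
So Lemma \ref{lem:tilt}(b) shows that $P_z$ is a supersolution for $(F,f)$ in $z+Q_{L_z}$. Moreover,
\begin{equation}\label{eq:pits}
P_z(z)<b(z),\qquad P_z\geq b\ \text{ on }z+\partial Q_{L_z},\qquad P_z(x)\geq\tfrac12\eta|x|^2\ \text{ on }z+\ov Q_{L_z}.
\end{equation}
The first two inequalities are immediate from the definition of $\phi_z$, and so is the third when $L_z=\ell$. When $L_z>\ell$, every $x$ in the box has $|x|\geq L_z$, and \eqref{eq:ell} gives $5h_{L_z}\leq\frac12\eta L_z^2\leq\frac12\eta|x|^2$.

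Each site lies in finitely many of the boxes, so we may define
\[
W(x)=\min\{P_z(x):x\in z+\ov Q_{L_z}\}.
\]
Fix $x$, and let $z$ attain the minimum. Since $W(x)\leq P_x(x)<b(x)$, \eqref{eq:pits} shows that $x\in z+Q_{L_z}$. We have $W=P_z$ at $x$ and $W\leq P_z$ at the neighbors of $x$. Therefore
\[
\Delta W(x)+F-f_x(W(x))\leq\Delta P_z(x)+F-f_x(P_z(x))\leq0.
\]
Also $W(0)<b(0)\leq a$ and $W(x)\geq\frac12\eta|x|^2$. On any bounded time interval a solution grows at most linearly in $x$. Lemma \ref{lem:comparison} on large boxes thus gives $u(\cdot,t)\leq W$ for all $t$. Letting $a\to\infty$ proves the almost sure statement.

(b) Let $L$ be the smallest integer for which Corollary \ref{cor:window} applies and $B_1\rho_L\leq\eps/2$. Then $L\leq C\eps^{-1/(1/2-2\delta)}$. By Theorem \ref{thm:velocity} and Corollary \ref{cor:window}(a), almost surely
\[
\liminf_{t\to\infty}\frac{u(0,t)}{t}\geq v(F_c+\eps/2)\geq L^{-d-1/2}\geq c\,\eps^{2d+1+\gamma}.
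\]
By translation invariance, the same holds at every site.
\end{proof}

\section{Proof of Theorem \ref{thm:finite}}\label{sec:finite}
Both bounds come from the results of Section \ref{sec:proofs}, with two different choices of $\delta$.

\begin{proof}[Proof of Theorem \ref{thm:finite}]
We may assume that $L$ is large. First take $\delta=\gamma/4$, so that $4h\leq L^{3/2+\gamma}$. By Corollary \ref{cor:window}(b), with overwhelming probability
\[
F_L\geq F_c-B_1\rho\geq F_c-L^{-1/2+2\gamma}.
\]

Next take $\delta=2\gamma/3$, so that $L^{3/2+\gamma}+1\leq h$. Let $F=F_c+(B_1+B)\rho$, which is at most $F_c+L^{-1/2+2\gamma}$. Corollary \ref{cor:window}(a) gives $v(F-B\rho)\geq L^{-d-1/2}>2L^{-d-2}$. By Proposition \ref{prop:dichotomy}(b), it follows that $m_L(F,\tau)>3h$. Corollary \ref{cor:conc} then shows that, with overwhelming probability,
\begin{equation}\label{eq:high}
\max_{x\in Q_L}U[F,-1,\bar f](x,\tau)>2h-1.
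\end{equation}
Suppose that \eqref{eq:notrunc} holds and $F_L\geq F$. Then there is a time-independent supersolution $w$ for $(F,\bar f)$ in $Q_L$ with $0\leq w\leq h-1$. Lemma \ref{lem:cell}(c) with $s=-1$ gives $U[F,-1,\bar f]\leq h-1$, which is incompatible with \eqref{eq:high}. Hence $F_L<F$ with overwhelming probability.
\end{proof}

\end{document}
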